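# Field theories on topological 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine which four-dimensional topological field theories extend from smooth to topological manifolds. More precisely, for every tangential structure given by a vector bundle, we show that the functor from the smooth to the topological bordism category is an epimorphism, in both the non-extended and the extended setting. Extensions are therefore unique, and the relative Quillen cohomology vanishes. We then prove that a theory with idempotent complete target extends if and only if it does not distinguish any exotic $\mathbb R^4$ from the standard one. As an application, we deduce from the smooth cobordism hypothesis a classification of fully extended field theories on topological 4-manifolds with arbitrary tangential structure.

**Contents.** 1. Introduction. 2. Recollections. 3. The end of a $\theta$-manifold. 4. Functors on the topological cobordism category. 5. Exotic $\mathbb R^4$'s. 6. Application – the classification of extended field theories. 7. Smoothings and the h-principle.

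## 1. Introduction

The obstruction theory of higher categories was proposed by Lurie in [Lur09, §3.5] as a tool for comparing bordism categories. Harpaz, Nuiten and Prasma [HNP19] made it explicit for $(\infty,2)$-categories, by identifying Quillen cohomology with a limit over the twisted 2-cell $\infty$-category. Their main example is the inclusion $[1]\to\mathrm{Adj}$ of an arrow into the walking adjunction. This functor is far from an equivalence, yet its relative Quillen cohomology vanishes, in agreement with the fact that being a left adjoint is a property of an arrow [RV16]. In this paper we show that the same phenomenon governs the passage from smooth to topological 4-manifolds, and we identify the property in question.

Recall that the cobordism hypothesis classifies extended field theories on smooth manifolds. The problem for topological manifolds of dimension at least four is left open in [Lur09, Remark 2.4.30]. Given $\theta:B\to BO(d)$, one can compare smooth $\theta$-manifolds with topological manifolds whose tangent microbundle is lifted to $B$. When $d\neq4$, smoothing theory [KS77, Essay V] shows that the resulting functor of cobordism categories is fully faithful (see also [Nov26]). When $d=4$ it is in general neither full nor faithful. For example, $E_8\#E_8$ has a tangent vector bundle but no smooth structure [Fre82, Don83], and hence no handle decomposition. Even the comparison of classifying spaces by Gomez-Lopez and Kupers [GK22] excludes this dimension.

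Our goal is to describe the four-dimensional functor
$$i:\mathcal C=\mathrm{Cob}_4^{\theta}\longrightarrow\mathrm{Cob}_4^{\theta,\mathrm{Top}}=\mathcal D$$
by a universal property. Let $Z:\mathcal C\to\mathcal E$ be a field theory, that is, a symmetric monoidal functor of $\infty$-categories. Let $R$ be a smooth manifold homeomorphic to $\mathbb R^4$, exhausted by compact smooth domains $D=K_0\subset K_1\subset\cdots$, where $D$ is a standard disc. A $\theta$-structure on $R\setminus\operatorname{int}D$ yields a sequence
$$Z(\partial D)\longrightarrow Z(\partial K_1)\longrightarrow Z(\partial K_2)\longrightarrow\cdots.$$
We call $Z$ **blind** if the first term always maps isomorphically to this sequence, viewed as an ind-object of the homotopy category of $\mathcal E$. For an oriented theory with values in vector spaces this simply says that $Z(S^3)\cong\operatorname{colim}_nZ(\partial K_n)$, as is the case for the standard $\mathbb R^4$. Our main theorem is the following (see Theorems 4.1 and 5.1):

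**Theorem 1.1.** *Let $\theta:B\to BO(4)$ be a tangential structure.*

1. *For every $\infty$-category $\mathcal E$, the functor $i^*:\mathrm{Fun}(\mathcal D,\mathcal E)\to\mathrm{Fun}(\mathcal C,\mathcal E)$ is fully faithful.*
2. *A field theory $Z:\mathcal C\to\mathcal E$ with idempotent complete target extends to a field theory on $\mathcal D$ if and only if it is blind. The space of extensions is then contractible.*

Thus a blind oriented theory has a canonical value on $E_8\#E_8$. On the other hand, a theory which distinguishes two homeomorphic closed simply connected 4-manifolds must also detect an exotic $\mathbb R^4$.

The result persists for extended theories. Call an $(\infty,4)$-category **locally idempotent complete** if idempotents split in the $\infty$-category of 3-morphisms between any two parallel 2-morphisms. In §6 we prove:

**Theorem 1.2.** *For $\theta:B\to BO(4)$, the functor $\mathrm{Bord}_4^\theta\to\mathrm{Bord}_4^{\theta,\mathrm{Top}}$ is an epimorphism of symmetric monoidal $(\infty,4)$-categories, and its relative cotangent complex vanishes. A fully extended theory with locally idempotent complete target extends along it if and only if its non-extended part is blind.*

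Neither theorem uses the cobordism hypothesis. Combining them with it, we obtain an answer to Lurie's question in dimension four. It covers all tangential structures, including those which do not come from a vector bundle, such as an orientation of the tangent microbundle (see Theorem 6.4).

**Corollary 1.3.** *Assume the smooth cobordism hypothesis in dimension four. Let $\mathbb E$ be a locally idempotent complete symmetric monoidal $(\infty,4)$-category with duals, and let $\mathbb E^{\mathrm{bl}}$ be the space of objects whose framed field theory is blind. Then the action of $O(4)$ on $\mathbb E^{\mathrm{bl}}$ extends to $\mathrm{Top}(4)$. For every $\theta:B\to B\mathrm{Top}(4)$, with associated principal bundle $\widetilde B$, we have*
$$\mathrm{Map}^\otimes(\mathrm{Bord}_4^{\theta,\mathrm{Top}},\mathbb E)\simeq\mathrm{Map}_{\mathrm{Top}(4)}(\widetilde B,\mathbb E^{\mathrm{bl}}).$$

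Informally, the proof runs as follows. A topological cobordism can be smoothed away from finitely many points, and the space of such smoothings is contractible. Near each puncture one finds a possibly exotic $S^3\times\mathbb R$, to which we attach an ind-object of $\mathcal C$ in §3. In §4 we show that these ind-objects account for the entire difference between $\mathcal C$ and $\mathcal D$. In §5 we use duality to replace $S^3\times\mathbb R$ by $\mathbb R^4$. The required h-principle is stated in §2 and proven in §7.

Several ingredients come from earlier work. Smoothing theory for open 4-manifolds up to sliced concordance is due to Lashof, Taylor and Quinn [LT84, FQ90]. Freedman and Taylor [FT86] discovered that an exotic $\mathbb R^4$ can absorb the difference between smoothings of an open 4-manifold. Direct limits over exhaustions were used by Gadgil [Gad10] to detect exotic $\mathbb R^4$'s with Floer homology (see also [EHL26]). The idea that an h-principle on closed manifolds is controlled by the invertibility of collars appears in [Kup17]. The comparison of smooth with formally smooth 4-manifolds is advocated in [KK20]. Descent in the tangential structure is used for classifying spaces in [GK22], and for smooth extended theories in [GP20].

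## 2. Recollections

In this section we collect the preliminaries needed later. We discuss epimorphisms in §2.1 and a convenient language for moduli spaces in §2.2. Tangential structures and cobordism categories are recalled in §2.3 and §2.4. We write $\mathcal S$ for the $\infty$-category of spaces.

### 2.1. Epimorphisms

A morphism $A\to B$ in an $\infty$-category is an **epimorphism** if $\mathrm{Map}(B,E)\to\mathrm{Map}(A,E)$ is an inclusion of components for every $E$. We say that a map $A\to E$ **extends** if it lies in the image.

**Lemma 2.1.** *Let $\mathcal V$ be a cartesian closed presentable $\infty$-category.*

1. *A map of commutative monoids which is an epimorphism in $\mathcal V$ is an epimorphism of commutative monoids. A homomorphism extends along it if and only if its underlying map does.*
2. *An essentially surjective functor of $\mathcal V$-enriched $\infty$-categories which is an epimorphism on all mapping objects is an epimorphism. A functor extends along it if and only if it does so on each mapping object.*

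*Proof.* The space of natural transformations between diagrams $A,E:K\to\mathcal V$ is a limit of the spaces $\mathrm{Map}(A_k,E_{k'})$, indexed by the arrows $k\to k'$. Hence an objectwise epimorphism is an epimorphism, and a transformation extends along it as soon as its components do. Since $\mathcal V$ is cartesian closed, epimorphisms are stable under finite products. Taking $K=\mathrm{Fin}_*$ gives (1).

For (2), let $X$ be the space of objects of the source. Pulling back the target to $X$ changes it by a fully faithful and essentially surjective functor, which does not affect maps into enriched $\infty$-categories [GH15]. Once the map on objects is fixed, enriched functors are natural transformations of diagrams indexed by $\Delta_X^{\mathrm{op}}$, whose values are finite products of mapping objects. The first paragraph applies again. ∎

**Lemma 2.2.** *The relative cotangent complex of an epimorphism $A\to B$ in a presentable $\infty$-category $\mathcal V$ vanishes.*

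*Proof.* By definition $L_{B/A}$ is the cofiber of $\Sigma^\infty_+A\to\Sigma^\infty_+B$ in $\mathrm{Sp}(\mathcal V_{/B})$. As $\Sigma^\infty_+$ preserves pushouts, it is also the cofiber of the map induced by the equivalence $B\to B\sqcup_AB$. ∎

### 2.2. Presheaves on polyhedra

Let $\mathcal P$ be the category of nonempty open subsets of compact polyhedra, with continuous maps. A **presheaf** will mean a presheaf of spaces on $\mathcal P$. Its **realization** is $|F|=\operatorname{colim}_{[p]}F(\Delta^p)$. Realization preserves colimits and finite products, and sends the presheaf represented by $T$ to $\operatorname{Sing}T$. The stalk of $F$ at $x\in T$ is $\operatorname{colim}_{O\ni x}F(O)$, and a **local equivalence** is a map which is an equivalence on all stalks.

**Lemma 2.3.** *Realization inverts local equivalences.*

*Proof.* Its right adjoint sends a space $A$ to $T\mapsto\mathrm{Map}(\operatorname{Sing}T,A)$. This is a hypersheaf by [DI04], and local equivalences induce equivalences on maps into hypersheaves. ∎

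We call $F\to F'$ a **fibration** if $F(\Delta^\bullet)\to F'(\Delta^\bullet)$ is a Kan fibration of simplicial spaces, meaning that the relative horn restriction maps are surjective on components. Realization preserves pullbacks along fibrations [SAG, §A.5.4].

**Lemma 2.4.** *Let $\Phi\to\Gamma$ be a map to a presheaf of sets, and write $\Phi(T,\sigma)$ for its fiber over $\sigma\in\Gamma(T)$. Suppose that for all $T$, $\sigma$ and $x\in T$:*

*(a) the map $\operatorname{colim}_{O\ni x}\Phi(O,\sigma)\to\Phi(x,\sigma_x)$ is an equivalence;*

*(b) there are a neighborhood $O$ of $x$, a space $A$ and a map $A\to\Phi(O,\sigma)$ such that $A\to\Phi(y,\sigma_y)$ is an equivalence for every $y\in O$.*

*Then the homotopy fiber of $|\Phi|\to|\Gamma|$ over $\sigma\in\Gamma(*)$ is $\Phi(*,\sigma)$.*

*Proof.* The sections for which (b) holds with $O=T$ form a subpresheaf of $\Gamma$ with the same stalks. By Lemma 2.3 we may assume that it is all of $\Gamma$. Then $A\times T\to\Phi\times_\Gamma T$ is a local equivalence by (a), so the homotopy fiber of $|\Phi\times_\Gamma T|\to|T|$ over $y$ is $\Phi(y,\sigma_y)$. These maps therefore form a cartesian transformation of diagrams indexed by $\mathcal P_{/\Gamma}$. Its colimit is $|\Phi|\to|\Gamma|$, and the claim follows by descent in $\mathcal S$. ∎

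### 2.3. Tangential structures and smoothings

Until §6 we fix $\theta:B\to BO(4)$, represented by a vector bundle $\xi$ on a CW complex $B$. A **family** over $T\in\mathcal P$ is a topological submersion $M\to T$ whose fibers are 4-manifolds. A smooth structure on it is an atlas of product charts whose transition maps are fiberwise smooth, with all fiberwise derivatives continuous.

**Definition 2.5.** A **$\theta$-structure** on a family is a microbundle map $\ell$ from its vertical tangent microbundle to $\xi$. It consists of a map $b:M\to B$ and a germ along the diagonal of a map $M\times_TM\to\xi$, such that $\ell_m=\ell(m,-)$ is a chart from $(M_t,m)$ to $(\xi_{b(m)},0)$.

We call $\ell$ **smooth** if there is a smooth structure for which, near the diagonal, the $\ell_m$ are diffeomorphisms whose derivatives are jointly continuous in all variables. This smooth structure is then unique. A **smoothing** of $\ell$ is a homotopy $s$ of $\theta$-structures with $s_0=\ell$ and $s_1$ smooth.

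For a topological 4-manifold $M$ we write $\Theta^{\mathrm{sm}}(M)\subset\Theta(M)$ for the presheaves of smooth, respectively arbitrary, $\theta$-structures on $T\times M$. A **smooth $\theta$-manifold** will be a topological $\theta$-manifold together with a smoothing. This agrees with the usual notion. Indeed, the pairs $(\ell,s)$ inducing a given smooth structure form a space equivalent to that of bundle maps $TM\to\xi$, as one sees by contracting the homotopy and replacing each chart by its derivative.

**Remark 2.6.** Let $\ell^u$ be a homotopy of $\theta$-structures and let $\chi:M\to[0,1]$ be continuous. Then $m\mapsto\ell_m^{\chi(m)}$ is a $\theta$-structure. It is smooth if the homotopy is smooth for a smooth structure independent of $u$. We refer to this operation as **damping**.

The following two statements are versions of classical facts. Their proofs are deferred to §7.

**Lemma 2.7.** *Let $\sigma$ be a smooth structure on the family $T\times M$, let $K\subset M$ be compact, and let $r:T\to T_0$ be a retraction onto a compact subspace. Then over a neighborhood of $T_0$ there is a continuous family of homeomorphisms $h_t$ of $M$, supported in a fixed compact set and equal to the identity over $T_0$, such that $h^*\sigma=r^*\sigma$ near $K$.*

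**Proposition 2.8.** *The inclusion $\Theta^{\mathrm{sm}}\subset\Theta$ induces an equivalence on realizations for:*

1. *germs along $K$ extending a given smooth germ along $K_0$, where $K_0\subset K$ are compact subpolyhedra of dimension at most $3$ of a 4-manifold with an auxiliary smooth structure;*
2. *structures on $W\setminus F$ extending a given smooth germ along $\partial W$, where $W$ is a compact topological 4-manifold and $F\subset\operatorname{int}W$ is a finite set meeting every component;*
3. *structures on $\mathbb R^4$ and on $\mathbb R^4\setminus0$.*

### 2.4. Cobordism categories

Let $\mathcal D_0(T)$ be the set of closed smooth 3-manifolds $Y$ (taken from a set of representatives) equipped with a germ along $T\times Y\times0$ of a $\theta$-structure on $T\times Y\times\mathbb R$. By Moise's theorem no topological 3-manifold is omitted. In $\mathcal C_0(T)$ we add a germ of a smoothing which induces the product smooth structure.

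Let $\mathcal D_1(T)$ be the groupoid of bundles of compact topological cobordisms over $T$ between such objects, with germs of collars and a $\theta$-structure extending the given germs. In $\mathcal C_1(T)$ we again add a smoothing. Gluing defines non-unital categories, whose nerves are semi-simplicial presheaves $\mathcal C_\bullet\to\mathcal D_\bullet$. We will use that proper topological submersions are bundles, and that families of germs of collars and charts are locally trivial by isotopy extension; see [EK71] and [Sie72, §6].

The maps $\mathcal C_1\to\mathcal C_0\times\mathcal C_0$ and $\mathcal D_1\to\mathcal D_0\times\mathcal D_0$ are fibrations. To see this, take a family over a horn whose boundary has been extended to the simplex. Pull it back along a deformation retraction of the simplex, and correct the structure in a collar by damping.

It follows that $|\mathcal C_\bullet|$ and $|\mathcal D_\bullet|$ satisfy the Segal condition. Cylinders provide quasi-units, so by [Har15, Hau19] we obtain a functor of $\infty$-categories $i:\mathcal C\to\mathcal D$. These are the usual smooth and topological cobordism categories, whose mapping spaces are the moduli spaces of cobordisms. Disjoint union makes $i$ a symmetric monoidal functor. Every object $Y$ has a dual $Y^\vee$, obtained by reflecting $\mathbb R$, and the dual of a cobordism is the same $\theta$-manifold read backwards.

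## 3. The end of a $\theta$-manifold

In this section we associate ind-objects of $\mathcal C$ to noncompact manifolds, and introduce the two conditions which appear in our criteria.

**Construction 3.1.** Let $V$ be a smooth $\theta$-manifold with compact boundary and finitely many ends, a nonempty set of which are declared positive. A **cut** is a nonempty closed smooth hypersurface $N$, with a germ of a bicollar, which divides $V$ into two sides. The positive side contains the positive ends, and the negative side contains the boundary and all other ends. We write $N<N'$ if the closed positive side of $N'$ lies in the open positive side of $N$.

Cuts form a filtered poset with a cofinal sequence, and the regions between them define a functor from this poset to $\mathcal C$. We denote the resulting ind-object by $\langle V\rangle$, and its image under a functor $Z$ by $Z\langle V\rangle$.

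**Definition 3.2.** A **puncture** is a $\theta$-structure on $\mathbb R^4$ together with a smoothing on $\mathbb R^4\setminus0$. Declaring the inner ends to be positive, we obtain its **collar map**
$$\kappa:\langle\mathbb R^4\setminus D^4\rangle\longrightarrow\langle\mathbb R^4\setminus0\rangle.$$

The smooth structure of a puncture may be exotic, so round spheres need not be cuts.

**Definition 3.3.** A functor $Z:\mathcal C\to\mathcal E$ is **blind** if $Z(\partial D)\to Z\langle R\setminus\operatorname{int}D\rangle$ is an isomorphism in $\mathrm{Ind}(\mathrm{Ho}\,\mathcal E)$ for every smooth manifold $R$ homeomorphic to $\mathbb R^4$, every smoothly embedded 4-disc $D\subset R$, and every smooth $\theta$-structure on $R\setminus\operatorname{int}D$.

**Lemma 3.4.** *The functor $i$ is blind. Furthermore, for every puncture the map $i\kappa$ is an equivalence in $\mathrm{Ind}(\mathcal D)$, and its source and target are equivalent to $iS$ for some $S\in\mathcal C$.*

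*Proof.* Smooth cuts are cofinal among topologically bicollared cuts, so we may compute $i\langle V\rangle$ with any cofinal family of the latter. By the generalized Schoenflies theorem, $R\setminus\operatorname{int}D$ is homeomorphic to $S^3\times[0,\infty)$. In all cases we may therefore use concentric spheres. The regions between them are cylinders, and these are invertible in $\mathcal D$.

Finally, the $\theta$-structure $\ell$ of a puncture is homotopic near $0$ to $(m,m')\mapsto\ell_0(m')-\ell_0(m)$, by formula (7.1) below. This structure is smooth in the chart $\ell_0$, and we take $S$ to be a small round sphere in that chart. ∎

**Lemma 3.5.** *Let $f$ be a map between sequential ind-objects of an $\infty$-category $\mathcal E$. Suppose that in $\mathrm{Ind}(\mathrm{Ho}\,\mathcal E)$ the map $f$ is invertible and its source is isomorphic to a constant object. Then $f$ is an equivalence.*

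*Proof.* Suppose that $A_0\to A_1\to\cdots$ is isomorphic in $\mathrm{Ind}(\mathrm{Ho}\,\mathcal E)$ to $A$. After passing to a subsequence, its maps factor up to homotopy as $A_k\to A\to A_{k+1}$, with each composite $A\to A_{k+1}\to A$ homotopic to the identity. As $\mathbb N$ is free on a graph, both the given sequence and the constant one are cofinal in a sequence $A_0\to A\to A_1\to A\to\cdots$ in $\mathcal E$. So $f$ is a map between constant ind-objects, and its invertibility can be checked in $\mathrm{Ho}\,\mathcal E$. ∎

## 4. Functors on the topological cobordism category

In this section we prove the universal property of $\mathcal D$ as a plain $\infty$-category.

**Theorem 4.1.** *For every $\infty$-category $\mathcal E$, the functor $i^*:\mathrm{Fun}(\mathcal D,\mathcal E)\to\mathrm{Fun}(\mathcal C,\mathcal E)$ is fully faithful. If $\mathcal E$ is idempotent complete, then the following are equivalent for $Z:\mathcal C\to\mathcal E$:*

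*(a) $Z$ extends to $\mathcal D$.*

*(b) $Z(Y\sqcup\kappa)$ is an equivalence in $\mathrm{Ind}(\mathcal E)$ for every $Y\in\mathcal C$ and every collar map $\kappa$.*

*(c) The induced functor from $\mathcal C$ to the idempotent completion of $\mathrm{Ho}\,\mathcal E$ extends to $\mathcal D$.*

For a space-valued functor $G$ we evaluate ind-objects by taking colimits, and we say that $G$ **inverts collars** if all the maps $G(Y\sqcup\kappa)$ are equivalences of spaces. Writing $i_!$ for left Kan extension, the heart of the theorem is the following:

**Proposition 4.2.** *If $G:\mathcal C\to\mathcal S$ inverts collars, then $G(\emptyset)\to(i_!G)(\emptyset)$ is an equivalence.*

We proceed in three steps:

1. In §4.1 we write the two sides as tensor products of $G$ with the modules of smooth and of topological nullbordisms.
2. In §4.2 we resolve these modules by marking finitely many points, at which the smoothing is allowed to be singular in the topological case.
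3. In §4.3 we show that the tensor product with $G$ is unchanged when a marked point is allowed to become singular.

### 4.1. Modules

A **module** is a presheaf $X\to\mathcal C_0$ with an action of $\mathcal C_1$ by precomposition. Formally, it is a semi-simplicial presheaf $X_\bullet\to\mathcal C_\bullet$ with $X_q\simeq\mathcal C_q\times_{\mathcal C_0}X$ via the last vertex. Let $\mathcal G_\bullet\to|\mathcal C_\bullet|$ be the left fibration classified by $G:\mathcal C\to\mathcal S$, and form the bar construction
$$G\otimes X=\operatorname{colim}_q\ \mathcal G_q\times_{|\mathcal C_q|}|X_q|.$$
It has the following properties.

(M1) It preserves colimits in $X$, since colimits of spaces are universal.

(M2) It inverts every map of modules for which $|X|\to|X'|$ is an equivalence. Indeed, $\mathcal C_q\to\mathcal C_0$ is a fibration, so $|X_q|\simeq|\mathcal C_q|\times_{|\mathcal C_0|}|X|$.

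(M3) Let $X^{\mathrm{sm}}$ be the module of smooth cobordisms $Y\to\emptyset$, and let $X^{\mathrm{top}}$ be the module of topological cobordisms $iY\to\emptyset$. Their realizations classify $\mathcal C(-,\emptyset)$ and $\mathcal D(i-,\emptyset)$. Hence $G\otimes X^{\mathrm{sm}}\to G\otimes X^{\mathrm{top}}$ is the map of Proposition 4.2.

(M4) Let $\mathcal C(T)$ be the category of $T$-families, with identities freely adjoined. For $Y\in\mathcal C_0(T)$, let $G_T(Y)$ be the space of sections of $\mathcal G_0$ over $\operatorname{Sing}T\to|\mathcal C_0|$. Then $G\otimes X$ is the realization of the presheaf $T\mapsto G_T\otimes_{\mathcal C(T)}X(T)$. This follows by interchanging the two colimits, because $G_T(Y)\simeq G(Y_t)$ when $T$ is contractible and $t\in T$.

### 4.2. Resolution by marked points

Let $J\subset\mathbb N$ be a finite set. A **marking** of a family of nullbordisms $W\to T$, with labels $J$, is a germ along $T\times J\times0$ of a fiberwise open embedding $e:T\times J\times\mathbb R^4\to\operatorname{int}W$. Its **center** is the image of $T\times J\times0$. A marking is **full** if its center meets every component of every fiber. We order markings by restriction of labels.

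For $I\subset J$, let $X_{I,J}$ be the module of triples $(W,e,s)$. Here $W$ belongs to $X^{\mathrm{top}}$ and $e$ is a marking with labels $J$. The last entry $s$ is a smoothing of $W$ away from the center of $e|_I$, extending the given one along $\partial W$. Define simplicial modules
$$Q^{\mathrm{sm}}_q=\coprod_{J_0\subset\dots\subset J_q}X_{\emptyset,J_q},\qquad Q_q=\coprod_{J_0\subset\dots\subset J_q}X_{J_0,J_q},$$
whose structure maps restrict markings and smoothings. There is a map $Q^{\mathrm{sm}}_\bullet\to Q_\bullet$ covering $X^{\mathrm{sm}}\to X^{\mathrm{top}}$.

**Lemma 4.3.** *The maps $\operatorname{colim}_q|Q^{\mathrm{sm}}_q|\to|X^{\mathrm{sm}}|$ and $\operatorname{colim}_q|Q_q|\to|X^{\mathrm{top}}|$ are equivalences.*

*Proof.* The fibers of $Q_\bullet^{\mathrm{sm}}(T)\to X^{\mathrm{sm}}(T)$ are nerves of posets in which the empty marking is initial. This proves the first claim.

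For the second, let $Q'_q\subset Q_q$ be the part where $e|_{J_0}$ is full, and define $Q''_q$ in the same way but without the smoothing. It suffices to show that each of the maps
$$Q_\bullet\longleftarrow Q'_\bullet\longrightarrow Q''_\bullet\longrightarrow X^{\mathrm{top}}$$
becomes an equivalence after taking colimits and realizations.

For the outer maps we work on stalks, over a fixed germ of a family $W$. Given finitely many germs of markings, there is a full marking $f$ whose labels and center are disjoint from all of theirs. The relations $e\le e\cup f\ge f$ show that every finite subposet of the poset of full markings is nullhomotopic, so that this poset is contractible. Likewise, $(e,s)\le(e\cup f,s|)$ deforms any finite poset of pairs $(e,s)$ into the full part, and keeps the full part inside itself. Thus both outer maps induce local equivalences on colimits, and Lemma 2.3 applies.

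We claim that $|Q'_q|\to|Q''_q|$ is an equivalence for each $q$. Both presheaves are fibered over $\mathcal C_0$, by damping as in §2.4. We may therefore fix the boundary $Y$, and assume that its smoothing is a constant homotopy. Marked cobordisms without $\theta$-structure are locally trivial in families. Hence, up to local equivalence, our map is a disjoint union of homotopy quotients, by automorphism groups of marked cobordisms $W$, of the maps
$$\Theta(W)\times_{\Theta(W\setminus F)}\Psi(W\setminus F)\longrightarrow\Theta(W).$$
Here $F$ is the center of $e|_{J_0}$, all structures are fixed along $\partial W$, and $\Psi$ denotes $\theta$-structures equipped with a smoothing. Now $\Psi(W\setminus F)$ is the mapping path object of $\Theta^{\mathrm{sm}}(W\setminus F)\to\Theta(W\setminus F)$. Its projection to $\Theta(W\setminus F)$ is thus a fibration, and it is an equivalence on realizations by Proposition 2.8(2). The same then holds for its pullback. ∎

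### 4.3. Singular marked points

**Proposition 4.4.** *If $G$ inverts collars, then $G\otimes X_{\emptyset,J}\to G\otimes X_{I,J}$ is an equivalence for all $I\subset J$.*

*Proof.* We may assume that $J\ne\emptyset$. Let $\Gamma_{I,J}(T)$ be the set of germs along $T\times J\times0$ of $\theta$-structures on $T\times J\times\mathbb R^4$ with a smoothing away from $T\times I\times0$. Pulling back along the marking gives a map $X_{I,J}\to\Gamma_{I,J}$ which is invariant under the action. We will compute the homotopy fibers of $G\otimes X_{I,J}\to|\Gamma_{I,J}|$.

A **cap** for $\sigma\in\Gamma_{I,J}(T)$ consists of:

- a closed neighborhood $C$ of $T\times J\times0$ which is proper over $T$;
- a germ along $C$ of a representative of $\sigma$;
- a germ of a smooth bicollar $T\times N\times\mathbb R$ of the frontier of $C$.

The frontier is then an object $\partial C\in\mathcal C_0(T)$, and $C$ is an element of $X_{I,J}(T)$ with this boundary. Write $C<C'$ if $C'\subset\operatorname{int}C$ and the representatives agree along $C'$. The smooth cobordisms $C\setminus\operatorname{int}C'$ make $C\mapsto\partial C$ a functor from the poset $\mathrm{Cap}(T,\sigma)$ to $\mathcal C(T)$.

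Arbitrarily small caps exist near any $x\in T$: choose a cut in the fiber over $x$ and transport it by Lemma 2.7. The germs of caps at $x$ therefore form a filtered poset.

Gluing on the cap defines a map of modules
$$\coprod_{\sigma\in\Gamma_{I,J}(T)}\ \operatorname*{colim}_{C\in\mathrm{Cap}(T,\sigma)}\mathcal C(T)(-,\partial C)\longrightarrow X_{I,J}(T).$$
We claim that it is a local equivalence. On stalks, its fiber over $(W,e,s)$ is the filtered colimit over $C$ of the sets of structure preserving embeddings of $C$ in $W$ extending the germ $e$. Such an embedding exists for small $C$, and any two agree on a smaller cap, so this colimit is a point. By (M2), (M4) and the Yoneda lemma we conclude that $G\otimes X_{I,J}\simeq|\Phi|$, where $\Phi\to\Gamma_{I,J}$ has fibers
$$\Phi(T,\sigma)=\operatorname*{colim}_{C\in\mathrm{Cap}(T,\sigma)}G_T(\partial C).$$

Let us verify the hypotheses of Lemma 2.4. The stalk of $\Phi$ at $x$ is a colimit over the filtered poset of pairs $(O,C)$, where $O$ is a contractible neighborhood of $x$ and $C$ is a cap over $O$. For such a pair we have $G_O(\partial C)\simeq G(\partial C_x)$. The map $(O,C)\mapsto C_x$ is a map of filtered posets with cofinal image, and is hence cofinal. This proves (a).

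For (b), after rescaling we may represent $\sigma$ near $x$ on $J$ copies of the open ball $U$ of radius $3$. Apply Lemma 2.7 to $M=J\times(U\setminus0)$, with $T_0=\{x\}$ and $K=J\times\{1\le|v|\le2\}$. We obtain homeomorphisms $h_y$ of $J\times U$, for $y$ in a contractible neighborhood $O$ of $x$, such that the smooth structure of $h_y^*\sigma_y$ near $K$ is independent of $y$. Every cut $N$ of $\operatorname{int}K$ now gives a cap $C_N$ over $O$, whose fiber is the image under $h_y$ of the region inside $N$. Put
$$A=\operatorname{colim}_NG_O(\partial C_N).$$
For $y\in O$, the structure $h_y^*\sigma_y$ consists of $J$ punctures, and the map $A\to\Phi(y,\sigma_y)$ is obtained by applying $G$ to the disjoint union of their collar maps. Changing one component at a time, we can factor it into filtered colimits of maps of the form $G(Y\sqcup\kappa)$. It is therefore an equivalence, which proves (b).

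Thus the homotopy fiber of $G\otimes X_{I,J}\to|\Gamma_{I,J}|$ over $\sigma$ is $G\langle J\times(U\setminus0)\rangle$, formed with the smoothing $\sigma$. It does not depend on whether this smoothing has been extended across the centers. In the square
$$\begin{array}{ccc}G\otimes X_{\emptyset,J}&\longrightarrow&G\otimes X_{I,J}\\ \downarrow&&\downarrow\\ |\Gamma_{\emptyset,J}|&\longrightarrow&|\Gamma_{I,J}|\end{array}$$
the top map is consequently an equivalence on vertical homotopy fibers. Now apply Proposition 2.8(3) to smaller and smaller balls. It shows that both spaces in the bottom row map by equivalences to the space of germs of $\theta$-structures along $J\times0$. So the bottom map is an equivalence, and hence so is the top map. ∎

*Proof of Proposition 4.2.* By Proposition 4.4, each map $G\otimes Q^{\mathrm{sm}}_q\to G\otimes Q_q$ is an equivalence. Pass to the colimit over $q$, and apply Lemma 4.3 together with (M1)–(M3). ∎

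### 4.4. Proof of the main theorem

For use in §6, we carry out the remaining formal argument in slightly greater generality.

**Proposition 4.5.** *Let $\mathcal M$ and $\mathcal N$ be $\infty$-categories with actions $\sqcup$ of $\mathcal C$ and $\mathcal D$, and let $j:\mathcal M\to\mathcal N$ be a functor compatible with these actions. Assume that:*

1. *every object of $\mathcal N$ is a retract of an object in the image of $j$;*
2. *for all $Y',Y\in\mathcal M$ there are $H\in\mathcal C$ and $\eta:Y'\to Y\sqcup H$ such that composition with $\eta$ gives equivalences $\mathcal C(H,-)\simeq\mathcal M(Y',Y\sqcup-)$ and $\mathcal D(iH,\emptyset)\simeq\mathcal N(jY',jY)$.*

*Then $j^*:\mathrm{Fun}(\mathcal N,\mathcal E)\to\mathrm{Fun}(\mathcal M,\mathcal E)$ is fully faithful for every $\mathcal E$. If $\mathcal E$ is idempotent complete, its image consists of the functors which invert all the maps $Y\sqcup\kappa$ in $\mathrm{Ind}(\mathcal E)$.*

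*Proof.* For $G:\mathcal M\to\mathcal S$ and $Y\in\mathcal M$ there is a canonical map under $G(Y)$
$$i_!\big(G(Y\sqcup-)\big)(\emptyset)\longrightarrow(j_!G)(jY).$$
Both sides preserve colimits in $G$, and by (2) the map is an equivalence when $G$ is corepresentable. It is therefore always an equivalence. If $G$ inverts collars then so does $G(Y\sqcup-)$, and Proposition 4.2 shows that the unit $G\to j^*j_!G$ is an equivalence.

Conversely, every functor of the form $j^*F$ inverts collars by Lemma 3.4. Since $j^*$ is conservative by (1), the triangle identity shows that the counit is an equivalence. So $j^*$ identifies $\mathrm{Fun}(\mathcal N,\mathcal S)$ with the full subcategory of functors which invert collars.

Now embed $\mathcal E$ in $\mathrm{Fun}(\mathcal E^{\mathrm{op}},\mathcal S)$. We find that $j^*$ is fully faithful for $\mathcal E$. We also find that $Z$ has a presheaf-valued extension exactly when each $\mathrm{Map}(e,Z(-))$ inverts collars, which is the stated condition. By (1), this extension takes values in retracts of representable presheaves. ∎

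**Lemma 4.6.** *Every object $Y$ of $\mathcal D$ is a retract of an object in the image of $i$.*

*Proof.* Homotopic germs of $\theta$-structures define equivalent objects. By Proposition 2.8(1) we may thus assume that the structure is smooth for some, possibly exotic, smooth structure on $Y\times(-2\epsilon,2\epsilon)$. Choose a smooth cut $N$ between $Y\times0$ and $Y\times\epsilon$. The composite $Y\times0\to iN\to Y\times\epsilon$ is a cylinder, and is hence invertible. ∎

*Proof of Theorem 4.1.* The functor $i$ satisfies the hypotheses of Proposition 4.5, by Lemma 4.6 and by duality with $H=Y^\vee\sqcup Y'$. This gives full faithfulness and the equivalence of (a) and (b). Clearly (a) implies (c). If (c) holds, then Lemma 3.4 shows that in $\mathrm{Ind}(\mathrm{Ho}\,\mathcal E)$ the map $Z(Y\sqcup\kappa)$ is invertible, with source isomorphic to $Z(Y\sqcup S)$. Now Lemma 3.5 gives (b). ∎

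## 5. Exotic $\mathbb R^4$'s

Our goal in this section is to show that for field theories the criterion of Theorem 4.1 only needs to be tested on smoothings of $\mathbb R^4$. This completes the proof of Theorem 1.1.

**Theorem 5.1.** *Let $Z:\mathcal C\to\mathcal E$ be a field theory with idempotent complete target. The following are equivalent:*

1. *$Z$ extends to a field theory on $\mathcal D$.*
2. *$Z$ is blind.*
3. *For every $b\in B$, the framed theory obtained by restricting $Z$ along $\{b\}\to B$ is blind.*

*When an extension exists, the space of extensions is contractible.*

Let us call a smooth manifold homeomorphic to $S^3\times\mathbb R$ a **neck**. A **line** in a neck is a smooth properly embedded copy of $\mathbb R$ joining its two ends. In this section we only use connected cuts, which exist arbitrarily close to each end. We begin with two topological facts.

**Lemma 5.2.**

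1. *The complement of a line in a neck is homeomorphic to $\mathbb R^4$.*
2. *Let $R$ and $R'$ be smoothings of $\mathbb R^4$, with a diffeomorphism between neighborhoods of their ends. Then every framing of $R$ agrees near the end with a framing of $R'$.*

*Proof.* For (1), compactify the neck to $S^4$, so that the line becomes an arc $\alpha$. The complement of $\alpha$ is acyclic by Alexander duality. By general position, removing $\alpha$ from an open subset of $S^4$ changes neither $\pi_0$ nor $\pi_1$. Moreover, every neighborhood of an arc contains a smaller connected one which is nullhomotopic in it. Hence $S^4\setminus\alpha$ is contractible and simply connected at infinity, and such a 4-manifold is homeomorphic to $\mathbb R^4$ [Fre82, Corollary 1.2].

For (2), the obstruction is a class in $\pi_3SO(4)$. By the Schoenflies theorem and coning, the germ of the diffeomorphism extends to a homeomorphism $R\to R'$. The obstruction therefore vanishes in $\pi_3\mathrm{Top}(4)$. But $\pi_3SO(4)\cong\mathbb Z^2$ is detected by the Euler class and the rational Pontryagin class, and both are invariants of topological microbundles. ∎

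Until the proof of Theorem 5.1, all manifolds are framed and $Z$ is a blind framed theory with values in an **ordinary** symmetric monoidal category.

Let $S$ be the boundary of the standard framed disc, and let $\Lambda=\mathrm{Hom}(1,Z(S))$ be the commutative monoid of **local operators** (cf. [Reu20]). For $x\in\Lambda$ and a connected cobordism $W$, let $x\cdot Z(W)$ be the result of removing a framed disc from $W$ and inserting $x$. This is well defined because the space of framed discs in $W$ is connected. Using cylinders we obtain an action of $\Lambda$ on $Z(N)$ for each connected $N$. Connected cobordisms between connected objects induce equivariant maps.

**Lemma 5.3.** *Let $R$ and $R'$ be framed smoothings of $\mathbb R^4$ with the same framed end. Then there is a unit $u\in\Lambda$ such that $Z(K)=u\cdot Z(K')$ whenever $K\subset R$ and $K'\subset R'$ are bounded by the same cut, sufficiently far out.*

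*Proof.* By blindness, $\mathrm{Hom}(1,Z\langle R\rangle)$ is a free $\Lambda$-set on the class of $Z(K)$. It coincides with $\mathrm{Hom}(1,Z\langle R'\rangle)$, so it is also free on the class of $Z(K')$. The two generators differ by a unit. ∎

**Lemma 5.4.** *Let $L$ be a framed neck, each of whose ends is diffeomorphic to the end of a smoothing of $\mathbb R^4$. Then the map*
$$\lim_N\mathrm{Hom}(1,Z(N))\longrightarrow\operatorname*{colim}_N\mathrm{Hom}(1,Z(N))$$
*is bijective, where $N$ runs over the cuts of $L$.*

*Proof.* Let $R_-$ and $R_+$ be the two smoothings, oriented compatibly with $L$. Then $L'=R_-\#R_+$ is a neck with the same ends as $L$. Choose lines $\lambda\subset L$ and $\lambda'\subset L'$ which agree near the ends, and extend the identification of the ends over tubular neighborhoods of these lines. By Lemma 5.2(1), $L\setminus\lambda$ and $L'\setminus\lambda'$ are smoothings of $\mathbb R^4$ with the same end. By Lemma 5.2(2), we can frame $L'$ so that it agrees with $L$ near the ends and near the line.

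Choose $K$, $K'$ and $u$ as in Lemma 5.3. For cuts $N_-$ and $N_+$ close enough to the two ends, the cobordisms $W\subset L$ and $W'\subset L'$ between them contain $K$ and $K'$, with the same complement. Thus $Z(W)=u\cdot Z(W')$, and it suffices to prove the lemma for $L'$.

Let $P\subset L'$ be the connected sum sphere. Blindness for $R_+$ shows that $Z(P)$ is isomorphic to the ind-object of the positive end. Reading the negative half of $L'$ backwards, blindness for $R_-$ shows that $Z(P)^\vee$ is isomorphic to the ind-object formed by the $Z(N_-)^\vee$. Dually, the pro-object formed by the $Z(N_-)$ is isomorphic to $Z(P)$. So the limit and the colimit are both $\mathrm{Hom}(1,Z(P))$. ∎

An arbitrary neck gives rise to one of this special kind, as follows.

**Construction 5.5.** Let $V$ be a framed neck. Choose increasing cuts $N_k$, $k\in\mathbb Z$, tending to both ends, and a line $\lambda$ meeting each of them transversally in one point. After a homotopy we may assume that the framing is standard near a tube $D^3\times\lambda$ in which the cuts are horizontal. Write $W_{jk}$ for the region between $N_j$ and $N_k$, and indicate the removal of the open tube by a circle.

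For $j<k$, rounding the corners of $W_{jk}^\circ$ gives a cobordism $K_{jk}:\emptyset\to H_{jk}$, where
$$H_{jk}=(N_j^\circ)^\vee\cup(S^2\times[0,1])\cup N_k^\circ.$$
Since the framing is standard near the tube, this formula defines a framed 3-manifold for **all** $j$ and $k$. In the same way, for $j'\le j$ and $k\le k'$ we have cobordisms
$$W^\circ_{j'j}\cup(S^2\times[0,1]^2)\cup W^\circ_{kk'}:H_{jk}\longrightarrow H_{j'k'},$$
where $W_{jj}$ is understood to be a cylinder. They make $H$ a functor $\mathbb Z^{\mathrm{op}}\times\mathbb Z\to\mathrm{Ho}\,\mathcal C$. Filling in the tube gives a natural transformation
$$h_{jk}:H_{jk}\longrightarrow N_j^\vee\sqcup N_k.$$
For $j<k$, the composite $h_{jk}K_{jk}$ is $W_{jk}$, read as a cobordism out of $\emptyset$.

By letting the radius of the tube tend to zero as $k-j$ grows, we may view the $K_{jk}$ as domains exhausting $V\setminus\lambda$. The cobordisms above are then the regions between their boundaries.

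Finally, let $L$ be the union of the cobordisms $H_{-m,m}\to H_{-m-1,m+1}$ for $m\in\mathbb Z$. Its positive end is the end of $V\setminus\lambda$. As an unframed manifold, $L$ consists of two copies of $V^\circ$, glued along $S^2\times\mathbb R$ by the reflection of $\mathbb R$. It hence has an involution exchanging its ends, so that both are ends of smoothings of $\mathbb R^4$. Since $V^\circ$ is contractible, the end compactification of $L$ is a homotopy 4-sphere. By [Fre82] it follows that $L$ is a neck, and Lemma 5.4 applies to it.

Write $N\ll N'$ if $N<N'$ and the region between these cuts contains a neck which separates them. We denote all the maps induced by regions between cuts by $w$.

**Lemma 5.6.** *Let $N_-\le N\ll N'\le N_+$ be cuts in a framed neck $V$. Then there is a morphism $r:Z(N_+)\to Z(N_-)$ such that the composite*
$$Z(N)\xrightarrow{w}Z(N_+)\xrightarrow{r}Z(N_-)\xrightarrow{w}Z(N')$$
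*is equal to $w$.*

*Proof.* First apply Construction 5.5 to a neck separating $N$ from $N'$. The resulting domains exhaust a manifold homeomorphic to $\mathbb R^4$. After discarding and renumbering cuts, we therefore have
$$K_{0,1}\subset R_1\subset K_{-1,2}$$
for some open set $R_1$ homeomorphic to $\mathbb R^4$. Keep these four cuts and the segment of the line between them. Complete them to a sequence of cuts and a line $\lambda$ in $V$, in such a way that $N_-,N,N',N_+$ occur in the sequence. We now apply Construction 5.5 to $V$ with these choices.

By Lemma 5.4, the class of $Z(K_{0,1})$ in $\mathrm{Hom}(1,Z\langle L\rangle)$ comes from a compatible family of maps $1\to Z(H_{-m,m})$, $m\in\mathbb Z$. This family extends to a compatible family $x_{jk}:1\to Z(H_{jk})$ indexed by all pairs $(j,k)$. Let $r_{jk}:Z(N_j)\to Z(N_k)$ be adjoint to $Z(h_{jk})x_{jk}$. By the naturality of $h$,
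$$r_{j'k'}=w\,r_{jk}\,w\qquad(j'\le j,\ k\le k').\tag{5.1}$$

The elements $x_{0,1}$ and $Z(K_{0,1})$ have the same image in $Z\langle V\setminus\lambda\rangle$. Applying blindness to a disc in $R_1$, we see that $Z\langle R_1\rangle\to Z\langle V\setminus\lambda\rangle$ is invertible. So the two elements already agree on some cut of $R_1$, and hence on $H_{-1,2}$. It follows that $r_{-1,2}=w$. By (5.1), the map $r_{jk}$ from $N$ to $N'$ is then $w$ as well. Take $r$ to be the map $r_{jk}$ from $N_+$ to $N_-$, and apply (5.1) once more. ∎

*Proof of Theorem 5.1.* By Theorem 4.1 and Lemma 2.1(1), $i$ is an epimorphism of symmetric monoidal $\infty$-categories, and a field theory extends if and only if its underlying functor does. Lemma 3.4 shows that (1) implies (2), and (2) clearly implies (3).

Assume (3). By Theorem 4.1(c) we may suppose that $\mathcal E$ is an ordinary category. Since $Z$ is monoidal, it suffices to show that $Z(\kappa)$ is invertible for every puncture. Write $V_1=\mathbb R^4\setminus D^4$ and $V=\mathbb R^4\setminus0$. The map $V\to B$ is nullhomotopic, so the smooth $\theta$-structure of $V$ is homotopic to one induced by a framing. We may thus use Lemma 5.6. We need to show that for every $e\in\mathcal E$ the map
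$$\operatorname*{colim}_{N\subset V_1}\mathrm{Hom}(e,Z(N))\longrightarrow\operatorname*{colim}_{N\subset V}\mathrm{Hom}(e,Z(N))$$
is bijective.

Let $x:e\to Z(N)$ with $N\subset V$. Choose $N_-\le N$ in $V_1$, and $N'=N_+\gg N$ in $V$. Then $wx=w(rwx)$ comes from $N_-$, which proves surjectivity.

Suppose next that $N\subset V_1$ and that $x,y:e\to Z(N)$ agree on a cut $N_+$ of $V$. Choose $N'\gg N$ in $V_1$, and enlarge $N_+$ so that $N'\le N_+$. In $Z(N')$ we have $wx=wrwx=wrwy=wy$, which proves injectivity. ∎

### 5.1. Examples

In these examples $B=BSO(4)$ and the target is idempotent complete.

**Example 5.7.** Let $M$ be a closed oriented simply connected topological 4-manifold with vanishing Kirby–Siebenmann invariant. The map $\mathrm{Top}(4)/O(4)\to K(\mathbb Z/2,3)$ is 5-connected [FQ90, Theorem 8.7A], so $M$ has a unique compatible $\theta$-structure up to homotopy. A blind theory therefore has a canonical value on $M$, which is also its value on every smoothing of $M$. Consequently, a theory which distinguishes two smoothings of $M$ is not blind. In particular, the universal theory, from $\mathcal C$ to its idempotent completion, is not blind.

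**Example 5.8.** Suppose that the punctured $S^2\times S^2$ defines an invertible local operator $\sigma$, as it does in every semisimple theory [Reu20]. By sum-stable smoothing theory [FQ90, §8.6], a connected morphism $W$ of $\mathcal D$ between smooth objects becomes smooth after connected sum with $k$ copies of $S^2\times S^2$, uniquely up to increasing $k$. The formula $\sigma^{-k}\cdot Z(W\#k(S^2\times S^2))$ thus extends $Z$ at the level of homotopy categories. By Lemma 4.6 and Theorem 4.1(c), $Z$ itself extends uniquely.

## 6. Application – the classification of extended field theories

In this section we pass to extended theories. We write $\mathrm{Bord}_4^\theta$ for the bordism $(\infty,4)$-category of [Lur09, CS19]. We write $\mathrm{Bord}_4^{\theta,\mathrm{Top}}$ for the result of the same construction with topological manifolds, where cuts are required to be locally products. The latter is defined for any $\theta:B\to B\mathrm{Top}(4)$.

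We take these constructions as given, and use only the following description of them. Each is the completion of a symmetric monoidal 4-fold Segal space, whose multisimplices form the moduli spaces of $\theta$-manifolds cut into grids of composable bordisms. A $k$-manifold carries a $\theta$-structure on its product with $\mathbb R^{4-k}$, and the cuts in the first three directions are cylinders in the fourth. In particular, the 3-morphisms between two parallel 2-morphisms form the cobordism category of 3-manifolds with the prescribed boundary. The threefold loop categories $\Omega^3$ are $\mathcal C$ and $\mathcal D$.

**Theorem 6.1.** *Let $\theta:B\to BO(4)$. For $0\le k\le3$ the functor*
$$\Omega^k\mathrm{Bord}_4^\theta\longrightarrow\Omega^k\mathrm{Bord}_4^{\theta,\mathrm{Top}}$$
*is an epimorphism of $(\infty,4-k)$-categories, and also of symmetric monoidal ones. If $\mathbb E$ is locally idempotent complete, then a field theory $Z:\mathrm{Bord}_4^\theta\to\mathbb E$ extends if and only if $\Omega^3Z$ is blind.*

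*Proof.* Manifolds of dimension at most two can be smoothed relative to their boundary, and $\mathrm{Top}(4)/O(4)$ is 2-connected [FQ90, Theorem 8.7A]. Hence the functor is essentially surjective on objects, and on 1- and 2-morphisms with given smooth source and target.

Fix two parallel smooth 2-morphisms, and let $j:\mathcal M\to\mathcal N$ be the induced functor on $\infty$-categories of 3-morphisms. Disjoint union gives actions of $\mathcal C$ and $\mathcal D$. We claim that Proposition 4.5 applies.

For its first hypothesis, we repeat the proof of Lemma 4.6 using Proposition 2.8(1) with $K_0=\partial Y$. The smooth structure on $Y\times(-2\epsilon,2\epsilon)$ is then a product near the boundary, and we choose the cut to be horizontal there.

For the second, let $H$ be the closed 3-manifold obtained by gluing $Y^\vee$ and $Y'$ along their common boundary. A collar on $H$ can be regarded as a smooth 4-morphism $\eta:Y'\to Y\sqcup H$. Composition with $\eta$ merely attaches an external collar and introduces corners. It is therefore an equivalence on both smooth and topological moduli spaces.

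So $j$ is an epimorphism, and the first assertion follows by repeated use of Lemma 2.1. The same lemma shows that $Z$ extends if and only if its restriction to each $\mathcal M$ does. This restriction sends $Y\sqcup\kappa$ to $Z(Y)\otimes\Omega^3Z(\kappa)$. If $\Omega^3Z$ is blind, then this is an equivalence by Theorems 5.1 and 4.1, and $Z$ extends. The converse follows from Lemma 3.4. ∎

**Corollary 6.2.** *The relative cotangent complexes of the functors in Theorem 6.1 vanish, and so do their relative Quillen cohomology groups with arbitrary coefficients. In particular, restriction along the functor of twisted 2-cell $\infty$-categories*
$$\underline{\mathrm{Tw}}_2(\Omega^2\mathrm{Bord}_4^\theta)\longrightarrow\underline{\mathrm{Tw}}_2(\Omega^2\mathrm{Bord}_4^{\theta,\mathrm{Top}})$$
*does not change the limit of any diagram of spectra.*

*Proof.* The first statement is Lemma 2.2. By [HNP19, §4.5], the fiber of the restriction map on limits computes relative Quillen cohomology, up to a shift. ∎

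This proves Theorem 1.2. For structures which do not lift to $BO(4)$, uniqueness of extensions can fail: the Kirby–Siebenmann invariant defines an invertible theory of oriented topological manifolds which is trivial on smooth ones. We treat such structures by descent.

**Proposition 6.3.** *Let $B'\to B$ be a map over $B\mathrm{Top}(4)$ with 2-connected fibers, and let $B_\bullet$ be its Čech nerve. Then*
$$\operatorname{colim}_p\mathrm{Bord}_4^{B_p,\mathrm{Top}}\simeq\mathrm{Bord}_4^{B,\mathrm{Top}}$$
*as symmetric monoidal $(\infty,4)$-categories.*

*Proof.* The colimit is sifted, so we may ignore the monoidal structure. Let $\mathbb B$ be the 4-fold Segal space associated to $B$. The Segal spaces associated to $B_\bullet$ form a Čech nerve in each multidegree. Their colimit is hence the subobject $\mathbb B^0\subset\mathbb B$ of those multisimplices whose $B$-structure lifts to $B'$.

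By obstruction theory, a lift exists on every component which is not a closed 4-manifold. Call a closed connected $B$-manifold of dimension four **bad** if there is no lift. Thus $\mathbb B^0$ consists of the multisimplices without bad components.

Fix the first three indices, obtaining simplicial spaces $\mathcal A^0\subset\mathcal A$. It suffices to show that this inclusion is a categorical equivalence, that is, it induces an equivalence on maps into complete Segal spaces. The cuts in the first three directions divide a multisimplex into chambers, and each closed component lies in a single chamber.

Let $\mathcal F$ be the simplicial space whose $q$-simplices consist of a chamber and a chain $\emptyset\to Y_0\to\dots\to Y_q\to\emptyset$ whose composite is a bad manifold $M$. Let $\partial\mathcal F\subset\mathcal F$ be the part where the cobordism from $Y_0$ to $Y_q$ is not all of $M$. Write $\partial(\mathcal F^k)\subset\mathcal F^k$ for the $k$-fold pushout-product, and let $\mathcal A^k\subset\mathcal A$ consist of the simplices with at most $k$ bad components. Inserting the chains $Y_0\to\dots\to Y_q$ into the chosen chambers gives a square
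$$\begin{array}{ccc}\mathcal A^0\times\partial(\mathcal F^k)_{h\Sigma_k}&\longrightarrow&\mathcal A^{k-1}\\ \downarrow&&\downarrow\\ \mathcal A^0\times(\mathcal F^k)_{h\Sigma_k}&\longrightarrow&\mathcal A^k.\end{array}$$
In each degree the vertical maps are inclusions of components. Both complements are the space of simplices with exactly $k$ bad components, so the square is a pushout. Categorical equivalences are stable under colimits and pushout-products. We are therefore reduced to showing that $\partial\mathcal F\to\mathcal F$ is one.

This can be checked over a fixed chamber and a fixed $M$. There the map is
$$(\Delta^0\star P)\cup_P(P\star\Delta^0)\longrightarrow\Delta^0\star P\star\Delta^0,$$
where $P$ is the $\infty$-category of factorizations of $M$ into two nonempty cobordisms. Extending an $\mathcal E$-valued functor along this map amounts to a lifting problem for $P\to P\star\Delta^0$ against a left fibration $\mathcal E_{a/}\to\mathcal E$. If $P$ is weakly contractible, then $P\to P\star\Delta^0$ is coinitial and the space of lifts is contractible.

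To see that $P$ is weakly contractible we apply Lemma 2.3. It suffices to treat the poset of germs of families of proper nonempty domains $A\subset M$ with bicollared boundary, where $A<A'$ means $A\subset\operatorname{int}A'$. Take a finite subposet, and enlarge each of its members slightly to $A^+$, preserving the order. Choose a small disc disjoint from all their boundaries. Inside it, choose concentric discs $d_0<d_A$, with $d_A$ strictly increasing in $A$. Then $A<A^+\cup d_A>d_0$ is a nullhomotopy of the subposet. ∎

Recall that the **smooth cobordism hypothesis** in dimension four makes two assertions about a symmetric monoidal $(\infty,4)$-category $\mathbb E$ with duals [Lur09, Theorems 2.4.6 and 2.4.18]. First, evaluation at a point identifies framed theories with objects of $\mathbb E$. Second, for every $\theta:B\to BO(4)$ the restriction map
$$\mathrm{Map}^\otimes(\mathrm{Bord}_4^\theta,\mathbb E)\longrightarrow\lim_{b\in B}\mathrm{Map}^\otimes(\mathrm{Bord}_4^{\theta|b},\mathbb E)\tag{6.1}$$
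is an equivalence. Since [Lur09] gives an outline of the proof, we state it as an assumption. It is used only in the next theorem.

**Theorem 6.4.** *Assume the smooth cobordism hypothesis in dimension four, and let $\mathbb E$ be locally idempotent complete with duals. Then evaluation at a point gives an equivalence*
$$\mathrm{Map}^\otimes(\mathrm{Bord}_4^{\mathrm{fr},\mathrm{Top}},\mathbb E)\simeq\mathbb E^{\mathrm{bl}},$$
*and the topological analogue of (6.1) is an equivalence for every $\theta:B\to B\mathrm{Top}(4)$.*

*Proof.* The first statement follows from Theorem 6.1.

Suppose that $\theta$ lifts to $BO(4)$. By Theorem 6.1, the topological analogue of (6.1) is obtained from (6.1) by passing to certain components on both sides. These components correspond to each other by the equivalence of (2) and (3) in Theorem 5.1.

In general, let $B_\bullet$ be the Čech nerve of $B\times_{B\mathrm{Top}(4)}BO(4)\to B$. Each $B_p$ lifts to $BO(4)$, so the claim holds for it. Both sides take the colimit $B\simeq\operatorname{colim}_pB_p$ to a limit: the left side by Proposition 6.3, and the right side by construction. ∎

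The group $\mathrm{Top}(4)$ acts on $\mathrm{Bord}_4^{\mathrm{fr},\mathrm{Top}}$ by changing the framing, compatibly with the action of $O(4)$ on $\mathrm{Bord}_4^{\mathrm{fr}}$. It therefore acts on $\mathbb E^{\mathrm{bl}}$. The limit over $B$ is the space of equivariant maps $\widetilde B\to\mathbb E^{\mathrm{bl}}$, and Corollary 1.3 follows.

## 7. Smoothings and the h-principle

In this section we prove Lemma 2.7 and Proposition 2.8. The argument is the immersion-theoretic approach to smoothing theory (cf. [KS77, Essay V] and [LT84]), written in the language of §2.3.

*Proof of Lemma 2.7.* Using a fiberwise smooth partition of unity, choose a map $f:T\times M\to\mathbb R^n$ which is smooth for $\sigma$ and which, for $t$ near $T_0$, embeds a fixed neighborhood of $K$. For $t$ close to $T_0$, the nearest point projection from the image of $f_t$ to that of $f_{r(t)}$ is a diffeomorphism near $K$. Its inverse gives a continuous family of embeddings $\phi_t$ of a neighborhood of $K$ into $M$. They are smooth from $\sigma_{r(t)}$ to $\sigma_t$, with continuous derivatives, and they equal the inclusion over $T_0$.

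By [EK71, Theorem 5.1], embeddings close to the inclusion agree near $K$ with compactly supported homeomorphisms. These can be chosen continuously, with the identity assigned to the inclusion. This gives $h_t$. ∎

Recall that a sheaf of quasi-topological spaces is **flexible** if restriction of germs along compact sets $C'\subset C$ is a Serre fibration. It is **microflexible** if homotopies parameterized by a compact polyhedron lift for a short time. We use two theorems of Gromov [Gro86, §§2.2.1–2.2.2]:

- A microflexible diffeomorphism invariant sheaf on a smooth manifold restricts to a flexible sheaf on every piecewise smooth polyhedron of positive codimension.
- A map between flexible sheaves on a polyhedron which is a weak equivalence on germs at all points is a weak equivalence on sections.

*Proof of Proposition 2.8.* Both $\Theta$ and $\Theta^{\mathrm{sm}}$ are sheaves of quasi-topological spaces on which homeomorphisms act continuously. The sheaf $\Theta$ is flexible by damping.

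We claim that $\Theta^{\mathrm{sm}}$ is microflexible. Suppose we are given smooth structures $\ell_p$ near $C$, and a smooth homotopy $\ell_{p,u}$ of their restrictions to a neighborhood $U$ of $C'$. Apply Lemma 2.7 to the retraction $(p,u)\mapsto(p,0)$. For small $u$ we obtain homeomorphisms $h_{p,u}$, compactly supported in $U$, such that the smooth structure underlying $h^*\ell$ is independent of $u$ near $C'$. Damping extends $h^*\ell$ to a smooth homotopy near $C$. Pushing forward along $h$ gives the required lift for a short time.

Next consider germs at $0\in\mathbb R^4$. For $m,m'$ in a small ball, the formula
$$\ell^u_m(m')=\ell_{um}(m')-\ell_{um}(m)\in\xi_{b(um)},\qquad 0\le u\le1,\tag{7.1}$$
defines a homotopy of $\theta$-structures with $\ell^1=\ell$. It preserves smoothness. Moreover, $\ell^0$ is always smooth, for the smooth structure given by the chart $\ell_0$. Hence the germs of both sheaves deformation retract onto the same subobject, consisting of the structures $(m,m')\mapsto g(m')-g(m)$.

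Gromov's theorems now show that $\Theta^{\mathrm{sm}}\to\Theta$ is an equivalence on germs along $K$ and along $K_0$, and that the restriction maps between these are fibrations. Passing to fibers proves (1). Since isotopic embeddings induce homotopic restriction maps, (3) follows by taking $K$ to be a point or a round sphere.

For (2), choose an auxiliary smooth structure on $W\setminus F$. One exists because no component is compact [FQ90, §8.2]. Let $W_0\subset W\setminus F$ be a compact smooth domain which is a neighborhood of the complement of small open balls around $F$. Write $W_0^\circ$ for the complement of its frontier. Every component of $W_0$ has nonempty frontier, so $W_0$ is a regular neighborhood of a polyhedron $K\supset\partial W$ of dimension at most three. By (1), with $K_0=\partial W$, the assertion holds for $W_0^\circ$.

Finally, expanding the punctures radially gives an isotopy, fixed near $\partial W$, from the identity of $W\setminus F$ to an embedding into $W_0^\circ$. The map $|\Theta^{\mathrm{sm}}|\to|\Theta|$ for $W\setminus F$ is thus a homotopy retract of the map for $W_0^\circ$, and is therefore an equivalence. ∎
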